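\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{alphatheorem}{Theorem}
\renewcommand{\thealphatheorem}{\Alph{alphatheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}

\DeclareMathOperator*{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\e}{\varepsilon}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\renewcommand{\tilde}{\widetilde}
\renewcommand{\hat}{\widehat}
\renewcommand{\subset}{\subseteq}

\begin{document}

\title[M\"obius orthogonality for linear time and small space]{M\"obius orthogonality for sequences computable\\ in linear time and small space}
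\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the M\"obius function is orthogonal to the output of any algorithm which makes linearly many queries to the digits of its input in a large base, in any adaptively chosen order, and whose memory is a small constant proportion of the input length. The saving is a power, and a corresponding prime number theorem holds. This extends results on automatic and $q$-semimultiplicative sequences to random access machines running in linear time and sublinear space.
\end{abstract}

\maketitle

\section{Introduction}

The M\"obius function $\mu$ is expected to have no correlation with any bounded sequence $f$ of low complexity, in the sense that
\begin{equation}\label{eq:orth}
\sum_{n\le x}\mu(n)f(n)=o(x).
\end{equation}
When complexity is measured by entropy, this is Sarnak's conjecture \cite{Sar}. Sarnak also asked what happens when it is measured by the cost of computing $f(n)$ from the digits of $n$. He expected a negative answer for polynomial time. The positive answer is recorded by Kalai, Kumar and Volk as follows.

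\begin{conjecture}[{\cite[Conjecture 1.5]{KKV}}]\label{conj}
If $f(n)\in\{-1,1\}$ is computable in time polynomial in the number of digits of $n$, then \eqref{eq:orth} holds.
\end{conjecture}

Since this would imply $\mathsf P\ne\mathsf{NP}$, Kalai proposed to study the models of computation for which lower bounds are available. Green \cite{Gre} treated circuits of bounded depth and Bourgain \cite{Bou} treated Walsh functions. Several classes of algebraic circuits are covered in \cite{KKV}, where further references can be found.

A parallel line of work concerns digital sequences. Mauduit and Rivat proved prime number theorems for the sum of digits \cite{MR10} and for sequences of Rudin--Shapiro type \cite{MR15}. M\"ullner \cite{Mul} proved \eqref{eq:orth} for all automatic sequences, and M\"ullner and Shubin \cite{MS} recently obtained a prime number theorem for products of primitive automatic sequences in coprime bases. Konieczny \cite{Kon} proved \eqref{eq:orth} for $q$-semimultiplicative sequences, which are products of unimodular functions of boundedly many consecutive digits. In computational terms, each automatic or $q$-semimultiplicative sequence is produced by reading the digits once, in their natural order, with bounded memory. The proofs depend on the resulting fact that distant digits hardly interact.

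In this paper the digits may be read repeatedly, in an order which depends on what has been read so far, and the memory may be a constant proportion of the input. We use the standard non-uniform model for time and space. Let $N=q^L$. A \emph{$q$-way branching program} is a finite acyclic directed graph with a starting vertex, in which every vertex other than a sink is labelled by a position $0\le i<L$ and has $q$ outgoing edges, one for each digit. An integer $0\le n<N$ determines a path: at a vertex labelled $i$, follow the edge given by the $i$-th digit of $n$. Each edge carries a complex weight of modulus at most $1$, and the \emph{output} $f(n)$ is the product of the weights along the path. The \emph{length} of the program is the maximal number of edges on such a path, and its \emph{size} is the number of vertices. A random access machine whose read-only input consists of $L$ words of $\log_2q$ bits, and which runs in time $T$ with $S$ bits of memory, gives a program of length $O(T)$ and size $T2^{O(S)}$.

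For the primes, we compare the von Mangoldt function $\Lambda$ with Heath-Brown's model \cite{HB},
\[
\Lambda_R(n)=\sum_{d\le R}\frac{\mu(d)}{\varphi(d)}\sum_{\substack{a \bmod d\\ (a,d)=1}}e(an/d),\qquad e(t)=e^{2\pi i t}.
\]
The sum $\sum_{n\le x}\Lambda_R(n)f(n)$ is the Hardy--Littlewood prediction for $\sum_{n\le x}\Lambda(n)f(n)$. It depends only on the sums of $f$ over residue classes to moduli at most $R$.

\begin{alphatheorem}\label{thm:A}
For any $k\ge1$ and $0<\rho\le 1/10$ there exists $c>0$ with the following property. Let $q,L\ge1/c$, $N=q^L$ and $R=N^\rho$. Let $f$ be the output of a $q$-way branching program of length at most $kL$ and size at most $N^c$. Then for all $x<N$,
\begin{equation}\label{eq:main}
\Big|\sum_{n\le x}\mu(n)f(n)\Big|\le N^{1-c}
\quad\text{and}\quad
\Big|\sum_{n\le x}\big(\Lambda(n)-\Lambda_R(n)\big)f(n)\Big|\le N^{1-c}.
\end{equation}
\end{alphatheorem}

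Thus Conjecture \ref{conj} holds, with a power saving, for machines whose word size tends to infinity, whose running time is linear in the number of input words, and which use $o(\log N)$ bits of memory. Randomised machines are included, since the random choices can be fixed. The bound on the size is optimal up to the value of $c$, because a decision tree of length $L$ and size at most $2N$ computes $\mu$ itself. As for the length, the known lower bounds for explicit decision problems in this model are only slightly superlinear; see \cite{BJS,Ajt,BSSV}.

We do need the base to be large in terms of $k$, and we do not treat programs which query individual bits in an arbitrary order. For sequences defined by reading digits in their natural order this is no restriction, since digits can be grouped. As an example, recall from \cite{Kon} that a unimodular sequence $f$ is \emph{$q$-quasimultiplicative} if there is $r\ge0$ such that $f(n+m)=f(n)f(m)$ whenever $m<q^l$ and $q^{l+r}\mid n$ for some $l \geq 0$. This class contains the $q$-semimultiplicative sequences, as well as sequences of positive entropy, and is not covered by the main theorem of \cite{Kon}.

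\begin{corollary}\label{cor:quasi}
For any $q\ge2$ and any $q$-quasimultiplicative sequence $f$ there exists $c>0$ such that $\sum_{n\le x}\mu(n)f(n)\ll x^{1-c}$.
\end{corollary}

\subsection*{Convention}
The parameters $k$ and $\rho$ are fixed, as are all constants chosen in terms of them, and $q,L$ are assumed to be sufficiently large. We write $X\lesssim Y$ if $\abs X\le N^{o(1)}Y$ as $\min(q,L)\to\infty$, uniformly in all other data. In particular $q$, $\log N$, $(C\log q)^L$ for fixed $C$, and the number of divisors of any $n\le N$ are all $\lesssim1$. The letter $g$ denotes either $\mu$ or $\Lambda-\Lambda_R$. Note that $\Lambda_R=a_R*1$, where $a_R\lesssim 1$ is supported on $[1,R]$. Hence there is $1\le G\lesssim1$ with $\abs g\le G$ on $[1,N]$, and we put $g_X=G^{-1}g1_{[1,X]}$.

\subsection*{Notation}
We write $[L]=\{0,\dots,L-1\}$, and $m\sim M$ means $M<m\le2M$. The digit of $n\in\ZZ$ at position $i\in[L]$ is $\lfloor n/q^i\rfloor\bmod q$. For $T\subset[L]$, let $H(T)$ be the set of $0\le n<N$ whose digits vanish outside $T$. The symbol $\EE$ denotes an average and $\norm\theta$ is the distance from $\theta$ to $\ZZ$. For a finitely supported real function $u$ on $\ZZ$ we put $\hat u(\theta)=\sum_nu(n)e(n\theta)$ and $\Delta_hu(n)=u(n)u(n+h)$. For a finite set $D\subset\ZZ$, let $\tilde D$ be the law of the difference of two independent uniform elements of $D$; its Fourier transform is non-negative. The symbol $*$ denotes Dirichlet convolution for arithmetic functions, and additive convolution for measures on $\ZZ$.

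\section{Proof structure}

Our only non-classical input is the following recent theorem of OpenAI \cite{OAI}. It also follows from the formally verified proof of the Riemann hypothesis for Dirichlet $L$-functions described in \cite{Ban}. We use it only in Lemma \ref{lem:linear}.

\begin{theorem}\label{thm:QRH}
No Dirichlet $L$-function has a zero with real part greater than $11/12$.
\end{theorem}

We first replace programs by the following generalisation of $q$-semimultiplicative sequences, in which blocks of consecutive positions become arbitrary sets.

\begin{definition}
A sequence $f\colon\ZZ\to\CC$ is \emph{$(k,\e)$-local} if it is a finite product $\prod_jf_j$, where $\abs{f_j}\le1$, the value $f_j(n)$ depends only on the digits of $n$ at positions in a set $S_j\subset[L]$, and
\[
\max_j\abs{S_j}\le\e L,\qquad\sum_j\abs{S_j}\le kL.
\]
\end{definition}

\begin{alphatheorem}\label{thm:B}
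There exists $\e=\e(k,\rho)>0$ such that if $q,L\ge1/\e$ then every $(k,\e)$-local sequence satisfies \eqref{eq:main} with $c=\e$.
\end{alphatheorem}

The reduction is the usual decomposition of a branching program, as in \cite{BRS,BJS}.

\begin{proof}[Proof of Theorem \ref{thm:A} assuming Theorem \ref{thm:B}]
Cut each computation into $J$ segments of $\lfloor\e L\rfloor$ steps, where $J\le 2k/\e+1$ and a computation which reaches a sink stays there. Prescribe the vertex $v_j$ reached at the end of the $j$-th segment and the set $S_j$ of positions read during it. There are at most $(N^c2^L)^J$ possibilities, and those which occur satisfy $\abs{S_j}\le\e L$ and $\sum_j\abs{S_j}\le kL$.

Let $v_0$ be the starting vertex. Run the program on $n$ for one segment starting from $v_{j-1}$. Let $f_j(n)$ be the product of the weights encountered if this run reads exactly the positions in $S_j$ and ends at $v_j$, and let $f_j(n)=0$ otherwise. Then $f_j$ depends only on the digits in $S_j$, and $f$ is the sum of the products $\prod_jf_j$ over all the possibilities. If $c$ is small enough and $q\ge1/c$, there are at most $N^{\e/2}$ terms.
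\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:quasi}]
Let $c$ be given by Theorem \ref{thm:A} for $k=1$. Replacing $q$ by a power, we may assume that $q\ge1/c$ and $r=1$. Take the least $L$ with $q^L>x$. The value $f(n)$ is the product of the values of $f$ on the maximal blocks of non-zero digits of $n$, kept in their positions. It can be computed in one pass by remembering the current position and the current block. If we output $0$ when a block is longer than $cL/2$, then for large $L$ the program has size at most $N^c$. It errs on at most $LN(1-1/q)^{cL/2}$ inputs, which also saves a power of $N$.
\end{proof}

The criterion of K\'atai and Bourgain--Sarnak--Ziegler \cite{Kat,BSZ}, on which \cite{Kon} is based, gives neither a power saving nor information on primes. In Section \ref{sec:criterion} we prove a substitute. It reduces Theorem \ref{thm:B} to showing that $g(n)$ does not correlate with $f(mn)$ for most $m\sim M$, where $M$ is a small power of $N$.

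To show this, we write $f=F_1F_2$, where $F_1$ depends on few digits and $F_2$ ignores a small but well-spread set of digits. Up to carries, $F_1(mn)$ is then invariant under a very large set of shifts $B_m$, and $F_2(mn)$ under a small set $A_m$. Suppose that $g(n)$ resembles $f(mn)$ for many $m$. For $a\in A_m$ and $a'\in A_{m'}$, the function $\Delta_a\Delta_{a'}g$ should then be invariant under both $B_m$ and $B_{m'}$. We show in Section \ref{sec:dilates} that $B_m+B_{m'}$ is essentially independent of $m$ and $m'$. This allows $a$ and $a'$ to be averaged separately, and we conclude that $g$ has a large Gowers $U^3$ norm. That is ruled out in Section \ref{sec:quadratic}.

It is essential that the order of the Gowers norm is bounded absolutely. A proportion $\delta$ of the digits may be read very often. Discarding them costs a factor $N^{O(\delta)}$, which has to be offset by a saving independent of $\delta$.

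\section{Preliminaries}

Let $u$ be a real function supported on an interval of length $X\ge1$, and let $D_1,\dots,D_r\subset[-X,X]$ be non-empty sets of integers. We define
\[
\square(u;D_1,\dots,D_r)=\frac1X\sum_n\ \EE_{h_1\sim\tilde D_1,\dots,h_r\sim\tilde D_r}\Delta_{h_1}\cdots\Delta_{h_r}u(n),
\]
where $h\sim\tilde D$ means that $h$ has law $\tilde D$. Call a function on $D_1\times\dots\times D_r$ \emph{split} if it is a product $\Phi_1\cdots\Phi_r$, where $\abs{\Phi_j}\le1$ and $\Phi_j$ does not depend on the $j$-th variable. Throughout, $r$ is fixed. The following is standard; compare \cite{BNS,Gow}.

\begin{lemma}\label{lem:box}
If $\Phi^{(n)}$ is a split function for each $n\in\ZZ$, then
\[
\Big(\frac1X\sum_n\Big|\EE_{h\in D_1\times\dots\times D_r}u(n+h_1+\dots+h_r)\Phi^{(n)}(h)\Big|\Big)^{2^r}\ll\square(u;D_1,\dots,D_r).
\]
In particular, the right-hand side is non-negative.
\end{lemma}
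\begin{proof}
For fixed $n$, apply the Cauchy--Schwarz inequality once in each variable. This bounds the $2^r$-th power of the modulus of the inner average by
\[
\EE_{h^0,h^1}\prod_{\omega\in\{0,1\}^r}u(n+h_1^{\omega_1}+\dots+h_r^{\omega_r}).
\]
Only $O(X)$ values of $n$ contribute, so the claim follows from H\"older's inequality.
\end{proof}

For $T\subset[L]$ and $d\ge1$, call $D\subset\ZZ$ a \emph{$(T,d)$-set} if $0\in D$ and $dD$ lies in a translate of $H(T)$. By considering the most popular residue class of $H(T)$ modulo $d$, we see that there is always a $(T,d)$-set with at least $q^{\abs T}/d$ elements. The next lemma says that carries cost little in a large base. Removing digits by repeated use of Cauchy--Schwarz is an idea of Spiegelhofer \cite{Spi}.

\begin{lemma}\label{lem:carry}
Let $r\ge2$ and $f=F_1\cdots F_r$, where $\abs{F_j}\le1$ and $F_j$ depends only on the digits in $[L]\setminus T_j$. Let $D_j$ be a $(T_j,d)$-set, and let $u$ be real and supported on $[1,X]$, where $X\ge N/d$. Then for any $x$,
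\[
\Big|\frac1X\sum_{n\le x/d}u(n)f(dn)\Big|^{2^r}\lesssim\square(u;D_1,\dots,D_r).
\]
\end{lemma}
\begin{proof}
Replace $n$ by $n+h_1+\dots+h_r$ and average over $h_j\in D_j$. By Lemma \ref{lem:box}, it suffices to show that for each $y\in\ZZ$ the function
\[
(z_1,\dots,z_r)\mapsto (f1_{(-\infty,x]})(y+z_1+\dots+z_r),\qquad z_j\in H(T_j),
\]
is a linear combination of split functions with coefficients of total modulus $\lesssim1$.

Let $y_i$ and $z_{j,i}$ denote the digits of $y$ and $z_j$. There are at most $(r+1)^L$ possible sequences of carries $(c_i)$ in the addition modulo $N$. A given sequence, with $c_0=0$, occurs precisely when
\[
0\le y_i+\sum_jz_{j,i}+c_i-qc_{i+1}<q\qquad\text{for all }i\in[L],
\]
and these numbers are then the digits of the sum. For $i\notin T_j$ they do not involve $z_j$. So, once the carries are prescribed, $f(y+z_1+\dots+z_r)$ agrees with a split function.

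Each displayed condition confines $\sum_jz_{j,i}$ to an interval. Its indicator function is therefore a combination of characters modulo $rq$, with coefficients of total modulus $O(\log q)$. The condition $y+\sum_jz_j\le x$ is treated likewise, at a cost of $O(\log N)$. Each character is a product of functions of single variables $z_j$, and so can be absorbed into a split function. The total cost is at most $(C\log q)^L\log N\lesssim1$.
\end{proof}

\section{Orthogonality criterion}\label{sec:criterion}

For $2\le P\le N$ let $\mathcal P$ be the set of primes $p\sim P$. Define $s(1)=1$, $s(p)=-p/\abs{\mathcal P}$ for $p\in\mathcal P$, and $s=0$ elsewhere. Put
\[
v(n)=(s*1)(n)=\EE_{p\in\mathcal P}(1-p1_{p\mid n}).
\]
Then $s\lesssim1$, and $v\lesssim1$ on $[1,N]$. This is the weight from the Tur\'an--Kubilius inequality which underlies \cite{Kat}. It is not small on average, but its box norms are.

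\begin{lemma}\label{lem:v}
Let $P^{2^{r+2}}\le X\le N$, let $I\subset[1,X]$ be an interval, and suppose that each of $D_1,\dots,D_r\subset[-X,X]$ has at least $P$ elements. Then $\square(v1_I;D_1,\dots,D_r)\lesssim1/P$.
\end{lemma}
\begin{proof}
If $h_j\sim\tilde D_j$, the $2^r$ shifts $\omega\cdot h$, $\omega\in\{0,1\}^r$, are distinct with probability $1-O(1/P)$. Fix $h$ for which they are distinct. We must bound
\[
\EE_{(p_\omega)}\frac1X\sum_{n\in I'}\prod_\omega\big(1-p_\omega1_{p_\omega\mid n+\omega\cdot h}\big),
\]
where $I'\subset I$ is an interval and the $p_\omega\in\mathcal P$ are independent. The product has size and period at most $(2P)^{2^r}$, so it can be replaced by its mean with an error $O(1/P)$.

The mean factors over the distinct primes among the $p_\omega$. Suppose that $p$ occurs $j$ times. If the corresponding shifts are distinct modulo $p$, its factor is $1-j$. In particular, the factor vanishes if $j=1$. For the remaining $O(\log N)$ primes $p$ the factor is $O(P^{j-1})$. Now group the tuples $(p_\omega)$ according to which entries coincide. Each group of $j\ge2$ equal entries contributes a factor $\ll\abs{\mathcal P}^{-j}(\abs{\mathcal P}+P^{j-1}\log N)\lesssim1/P$.
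\end{proof}

The criterion rests on a variant of Vaughan's identity. Its point is that the bilinear sums have one short variable, and that the coefficient of the long variable is $g$ itself.

\begin{proposition}\label{prop:criterion}
Let $N^{3/4}\le Y\le N$ and $2\le P\le K\le N^{1/100}$. Let $F$ be supported on $[1,Y]$ with $\abs F\le1$, and suppose that
\begin{align}
\Big|\sum_{l\in I}v(l)F(dl)\Big|&\le\eta Y/d&&\text{for all $d\le Y/K$ and all intervals $I$},\tag{I}\label{I}\\
\EE_{m\sim M}\Big|\sum_ng(n)F(mn)\Big|&\le\eta Y/M&&\text{for all $P\le M\le K^4$}.\tag{II}\label{II}
\end{align}
Then $\sum_ng(n)F(n)\lesssim\eta Y+N^{1/2}$.
\end{proposition}
\begin{proof}
Put $\mu_P=\mu1_{[1,P]}$, $\lambda=\mu_P*s$ and $w=1_{\{1\}}-\lambda*v$. Thus $\lambda$ is supported on $[1,2P^2]$, and
\[
g=w*g+\lambda*v*g.
\]
Since $\mu_P*s*s$ agrees with $\mu$ on $[1,P]$, the function $w$ vanishes there. All coefficients below are $\lesssim1$.

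In the sum $\sum_{m,n}w(m)g(n)F(mn)$, the terms with $m\le K^4$ contribute $\lesssim\eta Y$ by \eqref{II}. For $m>K^4$ we have $w(m)=-\sum_{d_1l=m}\lambda(d_1)v(l)$, where necessarily $l>K$. These terms contribute $\lesssim\eta Y$ by \eqref{I} with $d=d_1n$.

It remains to treat $\lambda*v*g$. For $g=\mu$ it equals $\lambda*s$, which is supported on $[1,N^{1/2}]$. For $g=\Lambda-\Lambda_R$ we take the two parts separately. Multiplication by $\log$ is a derivation for Dirichlet convolution, so
\[
\lambda*v*\Lambda=\lambda*s*\log=\lambda*(v\log)-\mu_P*(s\log)*v.
\]
This contributes $\lesssim\eta Y$ by \eqref{I} with $d\le2P^2$ and partial summation. Finally, $\lambda*v*\Lambda_R=\mu_P*a_R*v*v$. We apply \eqref{I} to the first copy of $v$ if its argument exceeds $K$, and otherwise to the second copy if its argument exceeds $K$. What is left is supported on $[1,PRK^2]\subset[1,N^{1/2}]$.
\end{proof}

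\section{Quadratic uniformity}\label{sec:quadratic}

We begin with a routine consequence of Theorem \ref{thm:QRH}.

\begin{lemma}\label{lem:linear}
If $N^{1/2}\le X\le N$ then $\norm{\hat{g_X}}_\infty\lesssim XN^{-\rho/40}$.
\end{lemma}
\begin{proof}
Let $Q=N^{\rho/10}$, and write $\theta=a/d+\beta$ with $(a,d)=1$, $d\le X/Q$ and $\abs\beta\le Q/(dX)$. By the classical estimates in \cite[Chapter 13]{IK}, the sums of $\mu(n)e(n\theta)$ and of $\Lambda(n)e(n\theta)$ over $n\le X$ are $\lesssim X(1/d+d/X+X^{-2/5})^{1/4}$. The corresponding sum for $\Lambda_R$ is
\[
\lesssim\sum_{m\le R}\min(X/m,\norm{m\theta}^{-1})\lesssim X/d+R+d.
\]
This suffices if $d>Q$.

Suppose that $d\le Q$ and $y\le X$. By Theorem \ref{thm:QRH} and Perron's formula, the sums of $\mu$ and $\Lambda$ up to $y$ in any residue class modulo $d$ have their expected values, with error $\lesssim X^{11/12}$. Hence, up to errors $\lesssim QX^{11/12}$, the sums of $\mu(n)e(an/d)$ and $\Lambda(n)e(an/d)$ over $n\le y$ equal $0$ and $y\mu(d)/\varphi(d)$ respectively. Summing geometric series shows that the sum for $\Lambda_R$ is $y\mu(d)/\varphi(d)+O(QR^2)$. Partial summation gives $\hat{g_X}(\theta)\lesssim Q^2(X^{11/12}+R^2)$, which suffices.
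\end{proof}

The Gowers $U^3$ norm of $g_Y$ is given by
\[
\norm{g_Y}_{U^3}^8=Y^{-4}\sum_{h_1,h_2}\Big(\sum_n\Delta_{h_1}\Delta_{h_2}g_Y(n)\Big)^2.
\]
Quadratic uniformity of $\mu$ is due to Green and Tao \cite{GT}; see \cite{Len} for stronger quantitative results. We need a power saving, so we avoid the inverse theorem and use only Gowers's idea of finding additive quadruples of frequencies \cite{Gow}.

\begin{proposition}\label{prop:U3}
There exists $c_3=c_3(\rho)>0$ such that $\norm{g_Y}_{U^3}^8\lesssim N^{-c_3}$ for $N^{3/4}\le Y\le N$.
\end{proposition}
\begin{proof}
Put $u=g_Y$ and
\[
F_0(x)=Y^{-3}\sum_{h\in\ZZ^3}\ \prod_{\omega\in\{0,1\}^3\setminus\{0\}}u(x+\omega\cdot h).
\]
Then $\abs{F_0}\le1$ and $\norm u_{U^3}^8=Y^{-1}\sum_xu(x)F_0(x)$. We apply Proposition \ref{prop:criterion} to $F=F_01_{[1,Y]}$, with $K=N^{\rho/4000}$ and $P=K^{1/32}$. It suffices to verify its hypotheses with $\eta\lesssim P^{-1/64}$.

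For \eqref{I}, let $X=Y/d$ and $D=[0,X]\cap\ZZ$; we may assume that $I\subset[1,X]$. In $\sum_{l\in I}v(l)F_0(dl)$, replace $l$ by $l+e_1+e_2+e_3$ and $h_i$ by $h_i-de_i$, and average over $e_i\in D$. The factor indexed by $\omega$ does not depend on $e_i$ if $\omega_i=1$, so the product over $\omega\ne0$ is split. Only $O(Y^3)$ values of $h$ contribute. By Lemmas \ref{lem:box} and \ref{lem:v}, the sum is $\lesssim XP^{-1/8}$.

For \eqref{II}, let $X=Y/M$ and $b=g_X$. The condition $n\le Y/m$ can be expanded into characters at a cost of $O(\log N)$. So it is enough to show, for arbitrary real $\alpha_m$, that
\[
\kappa:=\EE_{m\sim M}\Big|\frac1X\sum_nb(n)e(\alpha_mn)F_0(mn)\Big|\le M^{-1/64}.
\]
Suppose that this fails. Summing over $h_3$ first, we have
\[
F_0(x)=Y^{-2}\sum_{\abs{h_1},\abs{h_2}<Y}z(h_1,h_2)u(x+h_1)u(x+h_2)u(x+h_1+h_2)
\]
with $\abs z\le1$. Apply Cauchy--Schwarz in $m,h_1,h_2$ and extend the sum to all $h_1,h_2\in\ZZ$. By orthogonality and Parseval's identity,
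\begin{align*}
\kappa^2X^2&\ll Y^{-2}\EE_{m\sim M}\sum_{\abs h<X}\int_0^1\big|\hat{\Delta_hb}(m\theta)\big|\,\big|\hat{\Delta_{mh}u}(\theta)\big|^3\,d\theta\\
&\le Y^{-1}\EE_{m\sim M}\sum_{\abs h<X}\sup_\theta\big|\hat{\Delta_hb}(m\theta)\,\hat{\Delta_{mh}u}(\theta)\big|.
\end{align*}
Hence there are $\gg\kappa^2X$ values of $h$, which we call good, for each of which there are $\gg\kappa^2M$ values of $m$ and frequencies $\phi(m)$ satisfying
\[
\big|\hat{\Delta_hb}(m\phi(m))\big|\gg\kappa^2X,\qquad\big|\hat{\Delta_{mh}u}(\phi(m))\big|\gg\kappa^2Y.
\]
Fix a good $h$. By the large sieve, a $1/X$-separated set on which $|\hat{\Delta_hb}|\gg\kappa^2X$ has $O(\kappa^{-4})$ points. So there are $\psi_h$ with $|\hat{\Delta_hb}(\psi_h)|\gg\kappa^2X$ and a set $\mathcal M$ of $\gg\kappa^6M$ of these values of $m$ such that
\begin{equation}\label{eq:psi}
\norm{m\phi(m)-\psi_h}\le1/X\qquad\text{for }m\in\mathcal M.
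\end{equation}

For suitable unimodular $z_m$ we have
\[
\sum_xu(x)\sum_{m\in\mathcal M}z_mu(x+mh)e(\phi(m)x)\gg\kappa^8MY.
\]
Apply Cauchy--Schwarz in $x$, write the two copies of $m$ as $m$ and $m+i$, substitute $y=x+mh$, and apply Cauchy--Schwarz in $(y,i)$. This removes $u$ and gives
\[
\sum_{m,i,j}\Big|\sum_{1\le y\le Y}e\big(y(\phi(m)-\phi(m+i)-\phi(m+j)+\phi(m+i+j))\big)\Big|\gg\kappa^{32}M^3Y,
\]
where $m,m+i,m+j,m+i+j\in\mathcal M$. The right-hand side is at least $M^{5/2}Y$. Therefore some term has $ij\ne0$ and
\[
\norm{\phi(m)-\phi(m+i)-\phi(m+j)+\phi(m+i+j)}\le M/Y=1/X,
\]
since all the other terms contribute $O(M^2Y)$. Multiply this relation by $\Pi=m(m+i)(m+j)(m+i+j)$, and use \eqref{eq:psi} together with the identity
\[
\Pi\Big(\frac1m-\frac1{m+i}-\frac1{m+j}+\frac1{m+i+j}\Big)=ij(2m+i+j)\ne0.
\]
It follows that $\psi_h$ is within $O(M^4/X)$ of a rational with denominator $O(M^3)$.

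The set of such points is covered by $O(M^{11})$ arcs of length $1/(MX)$, and on each arc $\hat{\Delta_hb}$ varies by $O(X/M)$. So a single $\psi$ satisfies $|\hat{\Delta_hb}(\psi)|\gg\kappa^2X$ for $\gg M^{-12}X$ good values of $h$. Consequently,
\[
M^{-13}X^3\ll\sum_h\big|\hat{\Delta_hb}(\psi)\big|^2=\int_0^1|\hat b(\theta)\hat b(\theta+\psi)|^2\,d\theta\le X\|\hat b\|_\infty^2.
\]
As $M^7\le K^{28}\le N^{\rho/100}$, this contradicts Lemma \ref{lem:linear}.
\end{proof}

\section{Dilated sets of digits}\label{sec:dilates}

In this section we construct the sets of shifts $A_m$ and $B_m$. Fix $0<\delta<1/100$ and put
\[
p_0=\frac{\delta^2}{4k},\quad k_0=\Big\lceil\frac{2k}{\delta^2}\Big\rceil,\quad\beta=\frac{\delta p_0^{k_0}}4,\quad t=\Big\lceil\frac1\beta\Big\rceil,\quad\gamma_0=\frac{\delta^2}t.
\]
Fix also $0<\gamma\le\gamma_0$. Let $N^\gamma\le M\le N^{\gamma_0}$ and $\ell=\lfloor\log_qM\rfloor$, so that $\gamma L/2\le\ell\le\gamma_0L$. In exponents of the form $O(\delta)$, the implied constant is always absolute.

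A \emph{window} is an interval $[w\ell,(w+1)\ell)\subset[L]$ with $w\in\ZZ$. Its \emph{top} consists of its last $\lceil\delta\ell\rceil$ positions. Given $A\subset[L]$, we call a window \emph{rich} if its top contains at least $\beta\ell$ elements of $A$. We first divide the factors of $f$ at random, in the manner of \cite{BSSV}.

\begin{lemma}\label{lem:divide}
Let $f$ be $(k,\e)$-local, with $\e$ small enough in terms of $k,\delta,\gamma$. Then there are $S,A\subset[L]$ and a factorisation $f=F_1F_2$ with $\abs{F_1},\abs{F_2}\le1$, where $F_1$ depends only on the digits in $S$ and $F_2$ only on those in $[L]\setminus A$. Moreover, $\abs S\le\delta^2L$ and all but at most $\delta L/\ell$ windows are rich.
\end{lemma}
\begin{proof}
Put each factor $f_j$ into $F_1$ independently with probability $p_0$, and otherwise into $F_2$. Let $S$ be the union of the sets $S_j$ for the factors in $F_1$, and let $A$ be the complement of the corresponding union for $F_2$. By Markov's inequality, $\abs S\le\delta^2L$ with probability at least $3/4$.

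Call a position light if it lies in at most $k_0$ of the sets $S_j$. At most $\delta^2L/2$ positions are not light. Hence all but at most $\delta L/\ell$ windows have at least $\delta\ell/2$ light positions in their top. For such a window, the number of these positions which lie in $A$ has mean at least $2\beta\ell$. Its variance is at most $\ell k_0\e L$, because the events $i\in A$ and $i'\in A$ are independent unless some $S_j$ contains both $i$ and $i'$. By Chebyshev's inequality, the probability that any such window fails to be rich is at most $k_0\e L^2/(\beta\ell)^2$. This is less than $1/2$ for small $\e$.
\end{proof}

Fix $S$ and $A$ as above. For $m\sim M$ let $A_m$ be an $(A,m)$-set with at least $q^{\abs A}/m$ elements. Although these sets are small, a sum of $t$ of them is usually very large.

\begin{lemma}\label{lem:A}
Let $\alpha=\EE_{m\sim M}\tilde A_m$. Then $\alpha^{*t}=\alpha_1+\alpha_2$, where $\alpha_1,\alpha_2\ge0$,
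\[
\hat{\alpha_1}\ge0,\qquad\norm{\alpha_1}_\infty\le N^{-1+O(\delta)},\qquad\norm{\alpha_2}_1\lesssim M^{-\delta}.
\]
\end{lemma}
\begin{proof}
The measure $\alpha^{*t}$ is the average of the measures $\tilde A_{m_1}*\dots*\tilde A_{m_t}$. Each of them has non-negative Fourier transform, and so is largest at $0$. It suffices to show that the value at $0$ is at most $N^{-1+O(\delta)}$ for all but a proportion $\lesssim M^{-\delta}$ of the tuples $(m_1,\dots,m_t)$. This value is at most
\begin{equation}\label{eq:Acoll}
(2M)^{2t}\,\PP\Big(\sum_{i=1}^t(z_i-z_i')\frac M{m_i}=0\Big),
\end{equation}
where $z_i,z_i'$ are independent and uniform in $H(A)$. Note that $(2M)^{2t}\le N^{O(\delta)}$.

Let $z_{i,w}=\lfloor z_i/q^{w\ell}\rfloor\bmod q^\ell$, define $z'_{i,w}$ likewise, and put
\[
\xi_w=\sum_{i=1}^t(z_{i,w}-z'_{i,w})\frac M{m_i}.
\]
The $\xi_w$ are independent, the sum in \eqref{eq:Acoll} is $\sum_wq^{w\ell}\xi_w$, and the terms below the $w$-th add up to less than $tq^{w\ell}$ in modulus. If the sum vanishes, each $\xi_w$ is thus confined to an interval of length $2t$ determined by the higher terms.

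Now $\xi_w$ is the difference of two independent copies of a random variable $\zeta$. With $\pi_n=\PP(n\le\zeta<n+1)$ we have $\sum_n\pi_n\pi_{n+h}\le\sum_n\pi_n^2$ for all $h$. Hence any interval of length $2t$ contains $\xi_w$ with probability $\ll_tQ_w$, where $Q_w=\PP(\abs{\xi_w}<1)$. The number of windows is bounded, so the probability in \eqref{eq:Acoll} is $\lesssim\prod_{w\text{ rich}}Q_w$.

Consider a rich window and let $j=\lceil\delta\ell\rceil$. Looking at the top digits, we see that $|z_{i,w}-z'_{i,w}|<q^{\ell-j}$ has probability at most $3q^{-\beta\ell}$. It therefore holds for all $i$ with probability at most $3^tq^{-\ell}$. If it fails for some $i$, then the values of $\xi_w$ obtained by varying $m_i$ are $q^{\ell-j}/(4M)$-separated, so $\abs{\xi_w}<1$ for a proportion $O(q^{j-\ell})$ of the $m_i$. The average of $Q_w$ over the tuples is thus $\lesssim q^{j-\ell}$.

By Markov's inequality, all but a proportion $\lesssim M^{-\delta}$ of the tuples satisfy $Q_w\le M^\delta q^{j-\ell}\le q^{-(1-4\delta)\ell}$ for every rich window. There are at least $(1-\delta)L/\ell-1$ rich windows, and the claim follows.
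\end{proof}

For the large sets a loss of $N^{O(\delta)}$ at this stage would be fatal, since it may exceed $M$. We therefore compare with a measure $\nu$ which is adapted to $S$ but does not depend on the multipliers.

\begin{lemma}\label{lem:B}
There exist $([L]\setminus S,m)$-sets $B_m$ for $m\sim M$, and a probability measure $\nu$ on $\ZZ$ with $\norm\nu_\infty\le N^{-1+O(\delta)}$, with the following property. For any $Z\ge1$, the pointwise bound
\[
\tilde B_m*\tilde B_{m'}\lesssim Z^{1/\gamma}\nu
\]
holds for all but a proportion $\lesssim1/Z$ of the pairs $m,m'\sim M$.
\end{lemma}
\begin{proof}
Cut $[L]$ into intervals of length $\lceil\ell/\delta\rceil$, discarding the remainder. Discard also the intervals containing more than $\ell/10$ elements of $S$; there are at most $10\delta^2L/\ell$ of them. From each remaining interval, repeatedly delete an initial or final segment in which $S$ has density greater than $1/10$, for as long as one exists. This removes at most $\ell$ positions from each interval. We call the resulting intervals \emph{runs}. There are at most $\delta L/\ell\le1/\gamma$ runs, each has length at least $3\ell$, and their total length is $(1-O(\delta))L$.

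Consider a run $[i_0,i_0+\ell')$. Put
\[
S'=(S-i_0)\cap[\ell'],\qquad\sigma=\abs{S'},\qquad Q=q^{\ell'},\qquad V=Q/M.
\]
Then $q^\sigma\le M^{1/10}$ and $V\ge M^{3/2}$. Let $D_m$ be an $([\ell']\setminus S',m)$-set with at least $Qq^{-\sigma}/m$ elements. We will prove that
\begin{equation}\label{eq:run}
\EE_{m,m'\sim M}\sum_h\tilde D_m(h)\tilde D_{m'}(h)\lesssim1/V.
\end{equation}

Let us first deduce the lemma. Take $B_m=\sum q^{i_0}D_m$, the sum being over the runs; it is a direct sum. Let $\nu$ be the law of $\sum q^{i_0}h$, where for each run $h$ is an independent uniform integer in $(-2V,2V)$. As $4V<Q$, this sum determines its terms. Hence $\norm\nu_\infty\le\prod V^{-1}\le N^{-1+O(\delta)}$. The measure $\tilde D_m*\tilde D_{m'}$ is supported on $(-2V,2V)$, and its maximum is the sum over $h$ in \eqref{eq:run}. By Markov's inequality, this maximum is at most $Z/V$ for every run, apart from a proportion $\lesssim1/Z$ of the pairs. Multiplying over the runs gives the lemma.

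We turn to \eqref{eq:run}. We have $\tilde D_m\le2q^\sigma/V$, and $\tilde D_m(h)=0$ unless
\[
\abs h<V\quad\text{and}\quad\norm{mh/q^{i+1}}<1/q\ \text{ for all }i\in S'.
\]
Majorise the first condition by a non-negative function whose Fourier transform is $O(V)$ and is supported on $\norm\theta\le1/V$. Majorise each of the others by a multiple of a Fej\'er kernel, with frequencies of modulus less than $q/2$ and coefficients $O(1/q)$. Since $C^\sigma\lesssim1$, expanding gives
\[
\sum_h\tilde D_m(h)\tilde D_{m'}(h)\lesssim\frac1V\#\big\{(\theta,\theta')\in\Gamma^2:\norm{m\theta+m'\theta'}\le1/V\big\},
\]
where $\Gamma$ consists of the sums $\sum_{i\in S'}a_iq^{-i-1}$ with integers $\abs{a_i}<q/2$. These sums are distinct modulo $1$.

Let $\pi(\theta)=\max_{\psi}\PP_{m\sim M}(\norm{m\theta-\psi}\le1/V)$. We claim that for all $T\ge1$,
\begin{equation}\label{eq:height}
\#\{\theta\in\Gamma:\pi(\theta)\ge1/T\}\lesssim T^{3/10}.
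\end{equation}
This implies \eqref{eq:run}, because the average number of pairs $(\theta,\theta')$ is at most
\[
\sum_{\theta,\theta'\in\Gamma}\min\big(\pi(\theta),\pi(\theta')\big)\lesssim\sum_{T=1,2,4,\dots}T^{-1}T^{3/5}\ll1.
\]

For $T\ge M^{1/3}$, \eqref{eq:height} follows from $\abs\Gamma\le M^{1/10}$. Suppose that $T<M^{1/3}$ and $\pi(\theta)\ge1/T$. Among the $\gg M/T$ corresponding values of $m$, two differ by some $1\le d\ll T$, and two differ by some $d'$ with $M/T\ll d'\le M$. Then $\norm{d\theta},\norm{d'\theta}\le2/V$. Write $\theta=a/d+\tau$ with $\abs\tau\le2/(dV)$. We have $\norm{d'a/d}\le2/V+2M/(dV)<1/d$, so $d'a/d$ is an integer. It follows that $\abs{d'\tau}\le2/V$, that is,
\[
\theta=a/d+O(T/Q),\qquad d\ll T.
\]

Let $j\ge0$ be minimal with $q^j\ge T$. Prescribe the coefficients $a_i$ of $\theta$ for $i<2j$ and for $i\ge\ell'-j$. By the construction of the runs, this can be done in at most $q^{3j/10}\lesssim T^{3/10}$ ways. The first group of coefficients determines $\theta$, and hence $a/d$, up to $O(T^{-2})$. This leaves $O(1)$ choices for $a/d$. For each of them, the integer $Q\theta$ lies in an interval of length $O(T)$, and the second group of coefficients determines it modulo $q^j$. This leaves $O(1)$ choices for $\theta$ and proves \eqref{eq:height}.
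\end{proof}

\section{Proof of the main theorem}

We can now estimate the bilinear sums. The Cauchy--Schwarz step which combines $B_m$ and $B_{m'}$ comes from the concatenation theory of Tao and Ziegler \cite{TZ}, in the quantitative form of \cite{Kuc,KKL}. Iterating that step raises the order of the norm, so we use it only once.

\begin{proposition}\label{prop:bilinear}
There exists $0<\gamma_0\le1/25$, depending only on $k$ and $\rho$, such that for any $0<\gamma\le\gamma_0$ there exists $\e>0$ with the following property. If $f$ is $(k,\e)$-local, $N^\gamma\le M\le N^{\gamma_0}$ and $x<N$, then
\[
\EE_{m\sim M}\Big|\sum_{n\le x/m}g(n)f(mn)\Big|\lesssim N^{1-\e}/M.
\]
\end{proposition}
\begin{proof}
We use the notation of Section \ref{sec:dilates}, with $\delta$ to be chosen in terms of $\rho$ alone. Let $X=N/M$ and $u=g_X$, and put
\[
\eta=\EE_{m\sim M}\Big|\frac1X\sum_{n\le x/m}u(n)f(mn)\Big|.
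\]
By Lemmas \ref{lem:divide} and \ref{lem:carry},
\[
\eta^4\lesssim\EE_m\square(u;A_m,B_m)=\frac1X\sum_nu(n)\EE_m\ \EE_{a\sim\tilde A_m,\,b\sim\tilde B_m}u(n+b)\Delta_bu(n+a).
\]
The Cauchy--Schwarz inequality in $n$ gives
\[
\eta^8\lesssim\EE_{m,m'}\ \EE_{b,b'}\frac1X\sum_nu(n+b)u(n+b')\EE_{a,a'}\Delta_bu(n+a)\Delta_{b'}u(n+a'),
\]
where $a'\sim\tilde A_{m'}$ and $b'\sim\tilde B_{m'}$. Write $a=a_2-a_1$ and $a'=a_2'-a_1'$ with $a_i\in A_m$ and $a_i'\in A_{m'}$, and replace $n$ by $n+a_1+a_1'$. The last two factors become a split function of $(a_1,a_1')$, while the first two form a translate of $\Delta_{b'-b}u$. By Lemma \ref{lem:box} and H\"older's inequality,
\[
\eta^{32}\lesssim\EE_{m,m'}\ \EE_{h\sim\tilde B_m*\tilde B_{m'}}\square(\Delta_hu;A_m,A_{m'}).
\]
The quantity being averaged lies in $[0,1]$. Hence Lemma \ref{lem:B} gives, for any $Z\ge1$,
\begin{equation}\label{eq:decoupled}
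\eta^{32}\lesssim Z^{-1}+Z^{1/\gamma}\EE_{h\sim\nu}\Psi_h(\alpha,\alpha),
\end{equation}
where $\alpha$ is as in Lemma \ref{lem:A} and $\Psi_h$ is the symmetric bilinear form
\[
\Psi_h(\pi,\pi')=\frac1X\sum_{n,a,a'}\pi(a)\pi'(a')\Delta_a\Delta_{a'}\Delta_hu(n).
\]

By Parseval's identity,
\[
\Psi_h(\pi,\pi')=\frac1X\sum_{a'}\pi'(a')\int_0^1\big|\hat{\Delta_{a'}\Delta_hu}(\theta)\big|^2\,\hat\pi(\theta)\,d\theta.
\]
If $\pi'$ is a probability measure, this is the integral of $\hat\pi$ against a positive measure of mass at most $1$. Since $\hat\alpha\ge0$, H\"older's inequality gives $\Psi_h(\alpha,\pi')^t\le\Psi_h(\alpha^{*t},\pi')$. Using this in each argument, and then Lemma \ref{lem:A}, we find
\[
\Psi_h(\alpha,\alpha)^{t^2}\le\Psi_h(\alpha^{*t},\alpha^{*t})\le\Psi_h(\alpha_1,\alpha_1)+2\norm{\alpha_2}_1.
\]
As $\hat{\alpha_1}\ge0$, the form $\Psi_h(\alpha_1,\pi')$ is increasing in $\pi'$. Replacing $\pi'=\alpha_1$ by the constant $\norm{\alpha_1}_\infty$, we obtain
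\[
\Psi_h(\alpha_1,\alpha_1)\le\frac{\norm{\alpha_1}_\infty}X\sum_a\alpha_1(a)\Big(\sum_n\Delta_a\Delta_hu(n)\Big)^2.
\]
Therefore, by Proposition \ref{prop:U3},
\[
\EE_{h\sim\nu}\Psi_h(\alpha_1,\alpha_1)\le\norm\nu_\infty\norm{\alpha_1}_\infty^2X^3\norm{g_X}_{U^3}^8\lesssim N^{O(\delta)-c_3}.
\]
Choose $\delta$ so that the last exponent is at most $-c_3/2$. This determines $\gamma_0$. We conclude that $\EE_{h\sim\nu}\Psi_h(\alpha,\alpha)\lesssim N^{-c'}$, where $c'=\min(c_3/2,\gamma\delta)/t^2$. Taking $Z=N^{\gamma c'/2}$ in \eqref{eq:decoupled} gives $\eta\lesssim N^{-\gamma c'/64}$. It remains to take $\e\le\gamma c'/64$ small enough for Lemma \ref{lem:divide}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $\gamma_0$ be as in Proposition \ref{prop:bilinear}, and put
\[
K=N^{\gamma_0/4},\qquad r=\lceil16k/\gamma_0\rceil+1,\qquad P=K^{2^{-r-2}}.
\]
Let $\e_1\le\gamma_0/16$ be admissible in Proposition \ref{prop:bilinear} for $\gamma=2^{-r-4}\gamma_0$, and let $f$ be $(k,\e_1)$-local. We apply Proposition \ref{prop:criterion} with $Y=N$ and $F=f1_{[1,x]}$. By Proposition \ref{prop:bilinear}, condition \eqref{II} holds with $\eta\lesssim N^{-\e_1}$.

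To verify \eqref{I}, group the factors of $f$ greedily so that $f=F_1\cdots F_r$, where each $F_j$ depends on at most $\gamma_0L/8$ positions. Let $T_j$ be the set of the remaining positions, so that $q^{\abs{T_j}}\ge N/K^{1/2}$. For $d\le N/K$ there is then a $(T_j,d)$-set $D_j$ with at least $K^{1/2}\ge P$ elements. Let $X=N/d$; we may assume that $I\subset[1,X]$. Lemmas \ref{lem:carry} and \ref{lem:v} give
\[
\Big|\frac1X\sum_{l\in I}v(l)F(dl)\Big|^{2^r}\lesssim\square(v1_I;D_1,\dots,D_r)\lesssim1/P.
\]
Hence
\[
\sum_{n\le x}g(n)f(n)\lesssim N^{1-\e_1}+NP^{-2^{-r}}+N^{1/2}.
\]
If $\e\le\e_1$ is small enough and $q,L\ge1/\e$, it follows that the sum has modulus at most $N^{1-\e}$, both for $g=\mu$ and for $g=\Lambda-\Lambda_R$.
\end{proof}

\begin{thebibliography}{BSSV03}

\bibitem[Ajt05]{Ajt}
M.~Ajtai. A non-linear time lower bound for Boolean branching programs. \emph{Theory Comput.}, 1:149--176, 2005.

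\bibitem[Ban26]{Ban}
W.~D. Banks. The Alp\"oge--Claude proof of the Riemann hypothesis. Preprint, arXiv:2612.09198, 2026.

\bibitem[BJS01]{BJS}
P.~Beame, T.~S. Jayram, and M.~Saks. Time-space tradeoffs for branching programs. \emph{J. Comput. System Sci.}, 63(4):542--572, 2001.

\bibitem[BNS92]{BNS}
L.~Babai, N.~Nisan, and M.~Szegedy. Multiparty protocols, pseudorandom generators for logspace, and time-space trade-offs. \emph{J. Comput. System Sci.}, 45(2):204--232, 1992.

\bibitem[Bou13]{Bou}
J.~Bourgain. M\"obius--Walsh correlation bounds and an estimate of Mauduit and Rivat. \emph{J. Anal. Math.}, 119:147--163, 2013.

\bibitem[BRS93]{BRS}
A.~Borodin, A.~Razborov, and R.~Smolensky. On lower bounds for read-$k$-times branching programs. \emph{Comput. Complexity}, 3(1):1--18, 1993.

\bibitem[BSSV03]{BSSV}
P.~Beame, M.~Saks, X.~Sun, and E.~Vee. Time-space trade-off lower bounds for randomized computation of decision problems. \emph{J. ACM}, 50(2):154--195, 2003.

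\bibitem[BSZ13]{BSZ}
J.~Bourgain, P.~Sarnak, and T.~Ziegler. Disjointness of Moebius from horocycle flows. In \emph{From Fourier analysis and number theory to Radon transforms and geometry}, pages 67--83. Springer, 2013.

\bibitem[Gow98]{Gow}
W.~T. Gowers. A new proof of Szemer\'edi's theorem for arithmetic progressions of length four. \emph{Geom. Funct. Anal.}, 8(3):529--551, 1998.

\bibitem[Gre12]{Gre}
B.~Green. On (not) computing the M\"obius function using bounded depth circuits. \emph{Combin. Probab. Comput.}, 21(6):942--951, 2012.

\bibitem[GT08]{GT}
B.~Green and T.~Tao. Quadratic uniformity of the M\"obius function. \emph{Ann. Inst. Fourier (Grenoble)}, 58(6):1863--1935, 2008.

\bibitem[HB85]{HB}
D.~R. Heath-Brown. The ternary Goldbach problem. \emph{Rev. Mat. Iberoamericana}, 1(1):45--59, 1985.

\bibitem[IK04]{IK}
H.~Iwaniec and E.~Kowalski. \emph{Analytic number theory}. American Mathematical Society, 2004.

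\bibitem[K\'at86]{Kat}
I.~K\'atai. A remark on a theorem of H. Daboussi. \emph{Acta Math. Hungar.}, 47(1-2):223--225, 1986.

\bibitem[KKL24]{KKL}
N.~Kravitz, B.~Kuca, and J.~Leng. Quantitative concatenation for polynomial box norms. arXiv:2407.08636, 2024.

\bibitem[KKV26]{KKV}
G.~Kalai, M.~Kumar, and B.~L. Volk. M\"obius-pseudorandomness for algebraic circuits. Preprint, arXiv:2611.21201, 2026.

\bibitem[Kon18]{Kon}
J.~Konieczny. M\"obius orthogonality for $q$-semimultiplicative sequences. arXiv:1808.06196, 2018.

\bibitem[Kuc23]{Kuc}
B.~Kuca. Multidimensional polynomial patterns over finite fields: bounds, counting estimates and Gowers norm control. arXiv:2304.10793, 2023.

\bibitem[Len23]{Len}
J.~Leng. Efficient equidistribution of nilsequences. arXiv:2312.10772, 2023.

\bibitem[MR10]{MR10}
C.~Mauduit and J.~Rivat. Sur un probl\`eme de Gelfond: la somme des chiffres des nombres premiers. \emph{Ann. of Math. (2)}, 171(3):1591--1646, 2010.

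\bibitem[MR15]{MR15}
C.~Mauduit and J.~Rivat. Prime numbers along Rudin--Shapiro sequences. \emph{J. Eur. Math. Soc.}, 17(10):2595--2642, 2015.

\bibitem[MS26]{MS}
C.~M\"ullner and A.~Shubin. Prime numbers in several bases. Preprint, arXiv:2612.37592, 2026.

\bibitem[M\"ul17]{Mul}
C.~M\"ullner. Automatic sequences fulfill the Sarnak conjecture. \emph{Duke Math. J.}, 166(17):3219--3290, 2017.

\bibitem[Ope26]{OAI}
OpenAI. The Quasi-Riemann Hypothesis: a zero-free half-plane $\operatorname{Re}s>7/8$, and The Quasi-Riemann Hypothesis (alternate $11/12$ proof). Preprints, 30 September and 5 October 2026. \url{https://github.com/openai/math}.

\bibitem[Sar12]{Sar}
P.~Sarnak. M\"obius randomness and dynamics. \emph{Not. S. Afr. Math. Soc.}, 43(2):89--97, 2012.

\bibitem[Spi20]{Spi}
L.~Spiegelhofer. The level of distribution of the Thue--Morse sequence. \emph{Compos. Math.}, 156(12):2560--2587, 2020.

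\bibitem[TZ16]{TZ}
T.~Tao and T.~Ziegler. Concatenation theorems for anti-Gowers-uniform functions and Host--Kra characteristic factors. \emph{Discrete Anal.}, Paper No.~13, 2016.

\end{thebibliography}

\end{document}
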